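\documentclass[doublecol]{epl2}
\usepackage{amsmath,amssymb}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}

\title{The lifetime of strong and weak chaos for nonlinear waves in disordered chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\pacs{05.45.-a}{Nonlinear dynamics and chaos}
\pacs{05.60.Cd}{Classical transport}
\pacs{63.20.Pw}{Localized modes}

\abstract{
Simulations of disordered chains with cubic nonlinearity show a crossover of the second moment $m_2$ from strong chaos ($t^{1/2}$) to weak chaos ($t^{1/3}$). For the nonlinear Schr\"odinger chain we prove a transport estimate that limits the lifetime of both laws. It holds at every disorder strength $W$, uniformly as $W\to0$. A layer of polylogarithmic width is opaque up to time $t$ if the nonlinear frequency shift in it stays below $\exp(-C\sqrt{\ln t}\,\ln\ln t)$. For times that are powers of $1/W$, the threshold is a power of $W$. Hence a packet whose density falls off with distance leaves the $t^{1/3}$ law by a time polynomial in the localization length, and asymptotically $m_2\le\exp(C\sqrt{\ln t}\,\ln\ln t)$. The participation number obeys this bound with no assumption on the density. The proof rests on a lower bound for integer combinations of $K$ Anderson eigenvalues, whose exponent is optimal up to a factor $\ln K$.
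}

\begin{document}
\maketitle

A linear wave in a one-dimensional random medium does not travel, because all normal modes (NMs) are exponentially localized \cite{A58,KS80}. This Anderson localization depends on interference, and is common to optical, acoustic and matter waves.

In many such media the wave also acts on itself, through the Kerr effect or through atomic collisions. The NMs then exchange norm, and simulations find that an initially compact packet spreads subdiffusively \cite{PS08,FKS09}.

Laptyeva \textit{et al.} \cite{L10}, following ref.~\cite{F10}, distinguished two stages of this spreading. While the nonlinear frequency shift exceeds the spacing of interacting NMs, the second moment grows as $t^{1/2}$ (strong chaos). Afterwards it approaches $t^{1/3}$ (weak chaos), which they proposed as the asymptotic law. Basko gave a kinetic theory of the first stage \cite{B14}, and argued that at strong disorder spreading is eventually slower than any power \cite{B11}.

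Rigorous results point the same way, but most are confined to the atomic limit, where the hopping is a small parameter $\epsilon$ as well. There localization lasts for any power of $1/\epsilon$ \cite{WZ09}, and even for times $\exp(c\ln^2\!\epsilon/\ln\abs{\ln\epsilon})$ \cite{BFG88,CSZ21,MSWZ26}. Without harmonic coupling, the peak of a packet stays above $\exp[-2(\ln t)^{3/4}]$ \cite{DGHH25}. The all-time bound $m_2\le t^\kappa$, with $\kappa$ small, is known if the nonlinear coefficient is also small and decays in space \cite{BW07}. (The preprint \cite{CS20} announces it without this decay, again in the atomic limit; ref.~\cite{MSWZ26} still lists that problem as open.) At fixed harmonic coupling, ref.~\cite{DHP23} treats the thermal Klein-Gordon chain, by a method that does not apply to the Schr\"odinger chain. The obstacle is that the NM frequencies are correlated. Known bounds on their integer combinations concern a fixed number of modes at fixed disorder \cite{FKS08,K11,LW22}. Strong chaos, however, lives at weak disorder.

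We first show that a dilute layer blocks transport, with explicit dependence on time and disorder. The time scale nearly equals that of the atomic limit. We then deduce that the weak chaos law ends at a time that is only a power of the localization length. The main new step is a nearly optimal small-divisor bound. It comes from a dimension-halving argument for the squares of solutions of the linear equation.

We study the disordered nonlinear Schr\"odinger (DNLS) chain
\begin{equation}
i\dot\psi_l=\epsilon_l\psi_l+\beta\abs{\psi_l}^2\psi_l-\psi_{l+1}-\psi_{l-1},\quad l\in\mathbb Z, \label{eq:dnls}
\end{equation}
with independent $\epsilon_l$, uniform in $[-W/2,W/2]$, and any real $\beta$. The norm $S=\sum_l\abs{\psi_l}^2$ is finite and conserved, and $S_J$ denotes its part in a set $J$. At weak disorder an NM occupies $V\sim W^{-2}$ sites, and the spacing of interacting NMs is $d\sim W^2$. We measure spreading in the site basis, by
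\[
m_2=S^{-1}\sum_l l^2\abs{\psi_l}^2,\qquad P=S^2\Big/\sum_l\abs{\psi_l}^4 .
\]

Fix an arbitrary $W_0$ and let $0<W\le W_0$. The letters $C,c$ denote positive absolute constants, and $O(1)$ denotes a constant depending only on $W_0$. For a time horizon $T$ put
\begin{equation}
w=\min(W,1),\quad \Lambda=\frac{\ln T}{w},\quad N=\frac{\ln T}{\ln\Lambda},
\end{equation}
so that $T=\Lambda^N$. We assume $N\ge3$ and $T\ge T_0$, where $T_0$ depends only on $W_0$. Taking $T_0$ large makes every $O(1)$ smaller than $\Lambda^{1/2}$. The threshold shift and the layer width are
\begin{equation}
\delta_T=\Lambda^{-C_0\sqrt{N\ln N}},\qquad b=\lceil\Lambda^5\rceil, \label{eq:thr}
\end{equation}
with an absolute constant $C_0$. For fixed $W$ and large $T$ we have $\ln(1/\delta_T)\le C\sqrt{\ln T}\,\ln\ln T$.

\textbf{Theorem.} \textit{With probability at least $1-1/T$ over the disorder, the following holds for all $\beta$ and all solutions of eq.~(\ref{eq:dnls}). Let $J$ be an interval or a half-line with its finite endpoints in $[-T^2,T^2]$. Let $J^+$ be $J$ enlarged by $b$ sites at each finite end. Suppose that $\abs\beta\abs{\psi_l}^2\le\delta_T$ on $J^+\setminus J$ during a time interval of length at most $T$. Then for all $t,t'$ in that interval}
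\begin{equation}
S_J(t)\le2S_{J^+}(t')+T^{-8}S. \label{eq:main}
\end{equation}

Nothing is assumed about the field outside the layers $J^+\setminus J$. It may be strongly chaotic or self-trapped.

We draw the consequences before giving the proof. Consider any packet initially supported in $\abs l\le L$, with $L\le T$, and let $\delta=\abs\beta\max_l\abs{\psi_l(0)}^2$. This includes the random-phase packets of ref.~\cite{L10}. For $F=\sum_l(1+\abs l)^4\abs{\psi_l}^2$, the continuity equation and H\"older's inequality give $\dot F\le CF^{3/4}S^{1/4}$. Therefore
\begin{equation}
\sum_l l^4\abs{\psi_l(t)}^2\le CT^4S\qquad(0\le t\le T). \label{eq:ball}
\end{equation}
Call a site hot if $\abs\beta\abs{\psi_l}^2>\delta_T$ at some time in $[0,T]$. Let $R$ be the larger of $L$ and the distance of the farthest hot site from the origin. Then
\begin{equation}
m_2(t)\le(R+b)^2+1\qquad(0\le t\le T). \label{eq:m2}
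\end{equation}
If $R+b\ge T^2$, this follows from eq.~(\ref{eq:ball}). Otherwise apply eq.~(\ref{eq:main}) with $t'=0$ to the two half-lines $\abs l>R+b$. They carry a norm of at most $2T^{-8}S$. By Cauchy-Schwarz and eq.~(\ref{eq:ball}), they add at most $CT^{-2}$ to $m_2$.

Suppose first that the packet is launched with $\delta\le\delta_T/8b$. As long as no site is hot, eq.~(\ref{eq:main}) with $J=\{l\}$ gives $\abs\beta\abs{\psi_l}^2\le7b\delta<\delta_T$ for $\abs l\le T^2$, and eq.~(\ref{eq:ball}) gives the same farther out. By continuity no site ever becomes hot, so $m_2\le(L+b)^2+1$ up to time $T$. Solving eq.~(\ref{eq:thr}) for $T$, the packet is frozen up to
\begin{equation}
T=\begin{cases}
\exp\big(c\ln^2\!\delta/\ln^2\abs{\ln\delta}\big), & W\text{ fixed},\ \delta\to0,\\[2pt]
W^{-cA^2/\ln A}, & \delta=W^A,\ W\to0,
\end{cases} \label{eq:freeze}
\end{equation}
where $A$ exceeds an absolute constant. The first line extends the time scale of refs.~\cite{BFG88,CSZ21,MSWZ26} to every disorder strength, at the cost of one factor $\ln\abs{\ln\delta}$ in the exponent. In the second line, the weak chaos rate $D\sim\delta^4/d^2$ of ref.~\cite{L10} would predict spreading after a time $W^{-4A-C}$. That rate therefore already fails for $\delta<d^{\,C}$.

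Now let $\delta$ be arbitrary. A thermalized packet that reaches a distance $\abs l$ has a density of order $S/\abs l$ there. We assume much less:
\begin{equation}
\abs\beta\abs{\psi_l(t)}^2\le B\abs l^{-1/2}\qquad(\abs l>L,\ 0\le t\le T), \label{eq:hyp}
\end{equation}
with $B,L\le\Lambda^3$. This allows $L\sim V$, and it allows a self-trapped core. Then $R\le\max(L,B^2/\delta_T^2)$, and eq.~(\ref{eq:m2}) bounds the effective exponent:
\begin{equation}
\frac{\ln m_2(T)}{\ln T}\le C\sqrt{\frac{\ln N}{N}} . \label{eq:alpha}
\end{equation}
The right side is far below $1/3$ once $N$ exceeds an absolute constant. \textbf{At weak disorder, a packet satisfying eq.~(\ref{eq:hyp}) has left both chaotic laws by a time $W^{-C}$.} For $\beta\sim1$, the scaling relations of ref.~\cite{L10} place the first crossover at $t\sim d^{-4}$. On a logarithmic time axis, the end of weak chaos thus lies within a constant factor of its beginning.

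For fixed $W$, apply the Borel-Cantelli lemma along $T=2^j$. Almost surely, every packet that satisfies eq.~(\ref{eq:hyp}) at all times, with some $B$, obeys
\begin{equation}
m_2(t)\le\exp\big(C\sqrt{\ln t}\,\ln\ln t\big)\quad\text{for large }t. \label{eq:sub}
\end{equation}

Three further conclusions need no assumption like eq.~(\ref{eq:hyp}). The first concerns the peak, and uses the last-crossing argument of ref.~\cite{DGHH25}. Let $\delta\ge\delta_T$ and $\abs\beta S\le T\delta_T$. If the largest shift at a time $t\le T$ is below $\delta_T$, take the last earlier time at which it equalled $\delta_T$, say at site $l$. Equation~(\ref{eq:ball}) gives $\abs l\le T^2$. Equation~(\ref{eq:main}) with $J=\{l\}$ then shows that the largest shift at time $t$ is at least $\delta_T/7b$. Hence
\begin{equation}
P(t)\le(7b\abs\beta S/\delta_T)^2\qquad(0\le t\le T).
\end{equation}
So for every $W$ and $\beta\ne0$, almost surely $P$ obeys the bound (\ref{eq:sub}). This improves the exponent $3/4$ of ref.~\cite{DGHH25} to $1/2+o(1)$, in a chain with hopping.

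Second, for $\beta\neq0$ and $p\ge1$ define
\[
\alpha_p=\limsup_{t\to\infty}\frac{\ln\big(1+\sum_l l^2\abs{\psi_l}^{2p}\big)}{\ln t}.
\]
Almost surely $\alpha_p=\alpha_1$ for all $p$. Indeed, $\abs{\psi_l}^2\le S$ gives $\alpha_p\le\alpha_1$. Conversely, a hot site at distance $R$ contributes $R^2T^{-o(1)}$ to the sum. So $R^2\le T^{\alpha_p+o(1)}$, and eq.~(\ref{eq:m2}) gives $\alpha_1\le\alpha_p$. A cloud of width $t^{\alpha/2}$ and density $t^{-\alpha/2}$ has $\alpha_1=\alpha$ and $\alpha_3=0$, with or without a trapped core. It is therefore impossible for any $\alpha>0$.

Third, the proof below uses only that the nonlinear coefficient is real and bounded by $\abs\beta$ within the layers. If the coefficient depends on the site and decays as $\abs l^{-\gamma}$, the layers beyond a distance of order $\delta_T^{-1/\gamma}$ satisfy the hypothesis automatically. Then eq.~(\ref{eq:sub}) holds almost surely, with $C/\gamma$ in place of $C$. This removes both smallness conditions of ref.~\cite{BW07} and replaces its power of $t$ by a subpolynomial bound.

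We turn to the proof of the theorem. As in refs.~\cite{BW07,WZ09}, we look for boxes that act as barriers. Put
\begin{gather*}
K=1+\big\lceil\sqrt{N/\ln N}\,\big\rceil,\quad r=\lceil\Lambda^2\rceil,\quad \ell=4Kr,\\
g=\Lambda^{-10},\qquad \eta=\exp[-(\ln T)^{3/2}].
\end{gather*}
Then $K\ge3$, $\ell\le C\Lambda^{5/2}\le\Lambda^3$ and $1/W\le\Lambda$. Also
\begin{equation}
K\ln K+N/K\le C\sqrt{N\ln N}\le CN. \label{eq:K}
\end{equation}
In particular $\eta$ is smaller than $\Lambda^{-CK\ln K}$ and than $T^{-C}$ for each fixed $C$, once $T_0$ is large.

Let $h$ be the linear part of eq.~(\ref{eq:dnls}) on the box $\{1,\dots,\ell\}$, with Dirichlet conditions. Its eigenvalues $\lambda_\nu$ are simple, and we label them in increasing order. Its real normalized NMs are $A_{\nu,l}$. The center $X_\nu$ is a site where $\abs{A_{\nu,l}}$ is largest, so that $\abs{A_{\nu,X_\nu}}\ge\ell^{-1/2}$. Call the box \textit{good} if

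(i) the eigenvalues are at least $g$ apart;

(ii) $\abs{A_{\nu,l}}\le\eta$ whenever $\abs{l-X_\nu}\ge r$;

(iii) every integer vector $k\ne0$ with $\sum_\nu\abs{k_\nu}\le2K$, supported on modes with $X_\nu\le\ell-2r$, satisfies
\begin{equation}
\Big|\sum_\nu k_\nu\lambda_\nu\Big|\ge\sigma:=\Lambda^{-C_1K\ln K}. \label{eq:dio}
\end{equation}

We show that, for a suitable absolute $C_1$, a box is good with probability at least $1/2$. The exponent in eq.~(\ref{eq:dio}) is optimal up to the factor $C_1\ln K$. To see this, note that by (ii) at least $\ell/2$ modes qualify in (iii). They give at least $(2r)^K$ sums of $K$ eigenvalues in a range $O(1)K$, so two of these sums differ by less than $\Lambda^{-K}$.

Property (i) follows from Minami's estimate \cite{M96}: an interval $I$ contains two or more eigenvalues with probability at most $\frac{\pi^2}{2}(\ell\abs I/W)^2$. Cover the spectrum by $O(1)/g$ overlapping intervals of length $2g$. Then (i) fails with probability at most $O(1)g\ell^2/W^2\le O(1)\Lambda^{-2}$.

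For (ii) we need the dependence of localization on $W$. We obtain it from the operator of ref.~\cite{KS80} and an uncertainty principle, as in ref.~\cite{SVW98}. Let $G=(h-E)^{-1}$ with $E$ real. Put $z_1=\epsilon_1-E$ and $z_j=\epsilon_j-E-1/z_{j-1}$. For $x<y$,
\[
G_{xy}=\frac{G_{yy}}{z_x\cdots z_{y-1}},\qquad G_{yy}=\frac1{z_y-z'},
\]
where $z'$ depends only on the sites to the right of $y$. On $L^2(\mathbb R)$ define $(\mathcal Cf)(z)=\mathbb E f(z+\epsilon-E)$ and the unitary map $(\mathcal Jf)(z)=f(-1/z)/\abs z$. The density of $z_x$ is at most $1/W$, and the function $\min(1,1/\abs{z-z'})$ has norm $2$. Therefore
\begin{equation}
\mathbb E\,\frac{\abs{G_{xy}}}{\max(1,\abs{G_{yy}})}\le2W^{-1/2}\norm{(\mathcal{JC})^{y-x}}. \label{eq:G}
\end{equation}

Let $\Pi$ project onto Fourier frequencies $\abs\omega\le1/8$. The multiplier of $\mathcal C$ has modulus $\abs{\sin(W\omega/2)/(W\omega/2)}$, whose square is at most $1-cw^2$ for $\abs\omega>1/8$. For a unit vector $f$ put $u=\mathcal Cf$ and $v=\mathcal Ju$. Then
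\[
\norm{\mathcal Cv}^2\le1-cw^2\Theta^2,\quad \Theta^2=\norm{u-\Pi u}^2+\norm{v-\Pi v}^2 .
\]
Let $\chi$ be the indicator of $[-1,1]$. The Hilbert-Schmidt norm of $\chi\Pi$ is below $1/3$. Since $\mathcal J$ exchanges $[-1,1]$ with its complement, $\norm{\chi u}^2+\norm{\chi v}^2=\norm u^2$. Hence $\norm u\le\frac{\sqrt2}{3}\norm u+\Theta$, and so $\Theta\ge\norm u/2\ge\norm{\mathcal Cv}/2$. It follows that $\norm{\mathcal{CJC}}\le e^{-cw^2}$. The right side of eq.~(\ref{eq:G}) is thus at most $CW^{-1/2}e^{-cw^2\abs{x-y}}$. By reflection the same bound holds for $x>y$.

Suppose that (i) holds, $y=X_\nu$ and $\abs{A_{\nu,x}}>\eta$. For $\abs{E-\lambda_\nu}\le\eta g/4\sqrt\ell$, the other modes contribute at most $2/g$ to $G_{xy}$, and $\abs{G_{yy}}\le1/\abs{E-\lambda_\nu}$. The ratio in eq.~(\ref{eq:G}) is then at least $\eta/2\sqrt\ell$. Its integral over $\abs E\le3+W/2$ is at least $\eta^2g/4\ell$. Apply Markov's inequality and sum over $\abs{x-y}\ge r$. The probability that (i) holds and (ii) fails is at most $\Lambda^C\eta^{-2}e^{-c\ln^2T}$, which is negligible.

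Property (iii) is the central point. The derivative of $\sum_\nu k_\nu\lambda_\nu$ with respect to $\epsilon_l$ is $\sum_\nu k_\nu A_{\nu,l}^2$. We must show that squares of NMs cannot cancel on all sites at once. For two modes this gradient approach is due to Klopp \cite{K11}.

Fix $m\le2K$ energies $E_i\in[-2-W/2,2+W/2]$, at least $g/2$ apart. A \textit{state} is a list $Y=(Y_1,\dots,Y_m)$ of real symmetric $2\times2$ matrices. The states form a Euclidean space of dimension $3m$. A site with potential $\epsilon$ acts on them by
\[
Y_i\mapsto M_iY_iM_i^{\mathsf T},\qquad M_i=\begin{pmatrix}\epsilon-E_i&-1\\1&0\end{pmatrix}.
\]
Let $q_j$ be the value of $\sum_i(Y_i)_{11}$ after $j$ sites. Put $j_*=\lceil\log_23m\rceil$ and $n=4mj_*\le CK\ln K$.

\textbf{Lemma.} \textit{With probability at least $1-\Lambda^{-10K}$ over $n$ random sites, every initial state satisfies}
\begin{equation}
\max_{0\le j\le n}\abs{q_j}\ge\Lambda^{-CK\ln K}\abs Y. \label{eq:lem}
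\end{equation}

To prove the lemma, consider a block of $4m$ sites and the linear map $\mathcal R:Y\mapsto(q_0,\dots,q_{4m})$. For potentials of size $O(1)$, the norms of $\mathcal R$, of the evolution across the block, and of its inverse are at most $\Omega=\Lambda^K$.

We begin with one special potential $\epsilon^*$, which need not lie in the support of the disorder. It equals $W/2+5$ on the first $2m$ sites and $W/2+6$ on the rest. On the first half, $M_i$ has trace $\theta_i\ge3$, eigenvalues $\rho_i^{\pm1}$ and eigenvectors $(\rho_i^{\pm1},1)$. Its action on $Y_i$ has eigenvalues $\rho_i^{2}$, $\rho_i^{-2}$ and $1$. The fixed matrices are the multiples of
\[
\begin{pmatrix}1&\theta_i/2\\ \theta_i/2&1\end{pmatrix}.
\]
Thus $q_0,\dots,q_{2m}$ is a linear combination of $2m+1$ geometric sequences. Their ratios $1,\rho_i^{\pm2}$ are of size $O(1)$ and at least $g/O(1)$ apart. Lagrange interpolation bounds each coefficient by $\Lambda^{CK}\abs{\mathcal RY}$. At the middle of the block, each $Y_i$ therefore lies within $\Lambda^{CK}\abs{\mathcal RY}$ of its line of fixed matrices. The second half gives the same conclusion with $\theta_i+1$ in place of $\theta_i$. The two lines meet at an angle of at least $1/O(1)$, so $Y_i$ itself is that small. Hence
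\begin{equation}
\abs{\mathcal R(\epsilon^*)Y}\ge\Lambda^{-CK}\abs Y\quad\text{for all }Y. \label{eq:star}
\end{equation}

Next we pass to random potentials. If a polynomial $p$ has degree at most $D$ in each of the $4m$ potentials, then
\begin{equation}
\mathbb E\,\abs{p(\epsilon)}^{-1/2D}\le\Lambda^{4m}\abs{p(\epsilon^*)}^{-1/2D}. \label{eq:remez}
\end{equation}
For one variable, factor $p$ and apply H\"older's inequality. Each complex root $z$ satisfies
\[
\mathbb E\Big|\frac{\epsilon^*-z}{\epsilon-z}\Big|^{1/2}\le1+O(1)\,\mathbb E\abs{\epsilon-\mathrm{Re}\,z}^{-1/2}\le\Lambda .
\]
Integrating one variable at a time gives eq.~(\ref{eq:remez}).

Let $\mathcal V$ be a fixed subspace of states, of dimension $e\ge1$. Let $\bar\mu$ be the geometric mean of the singular values of $\mathcal R$ restricted to $\mathcal V$. The Gram determinant $\bar\mu^{2e}$ is a polynomial of degree at most $4e$ in each potential. Equations (\ref{eq:star}) and (\ref{eq:remez}) give
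\[
\mathbb E\,\bar\mu^{-1/4}\le\Lambda^{CK},
\]
uniformly in $\mathcal V$ and $e$. If at least half of the singular values are below some $\kappa\le1$, then $\bar\mu\le\sqrt{\kappa\Omega}$. This has probability at most $\Lambda^{CK}\kappa^{1/8}$. We choose $\kappa=\Lambda^{-CK}$ so that the probability is at most $\Lambda^{-11K}$.

Now use $j_*$ consecutive blocks, and let $\mathcal V_0$ be the whole space. In block $j$, let $\mathcal V_j'\subset\mathcal V_j$ be spanned by the singular vectors of $\mathcal R|_{\mathcal V_j}$ with singular value below $\kappa$. Let $\mathcal V_{j+1}$ be the image of $\mathcal V_j'$ across the block. Each $\mathcal V_j$ depends only on the earlier blocks. So, with probability at least $1-j_*\Lambda^{-11K}$, every nonzero dimension drops by more than half at each block, and $\mathcal V_{j_*}=\{0\}$.

On this event take any $Y$. Put $\bar q=\max\abs{q_j}$ over all $n$ sites, and let $\Delta_j$ be the distance from $\mathcal V_j$ of the state entering block $j$. The nearest point $Z\in\mathcal V_j$ satisfies $\abs{\mathcal RZ}\le\Omega(\bar q+\Delta_j)$, and it lies within $\abs{\mathcal RZ}/\kappa$ of $\mathcal V_j'$. Therefore
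\[
\Delta_{j+1}+\bar q\le(3\Omega^2/\kappa)(\Delta_j+\bar q),\qquad \Delta_0=0 .
\]
Since $\Delta_{j_*}$ is the norm of the final state, $\abs Y\le(3\Omega^3/\kappa)^{j_*}\bar q$. This proves the lemma.

The lemma needs energies that are independent of the $n$ sites, whereas the $\lambda_\nu$ depend on all sites. We overcome this by working in the tails of the modes. For each $a<\ell-n$, apply the lemma on the sites $a+1,\dots,a+n$ to every $g/2$-separated list of at most $2K$ eigenvalues of the shorter box $\{1,\dots,a\}$. These eigenvalues are independent of those sites. There are at most $\Lambda^{8K}$ choices, so eq.~(\ref{eq:lem}) holds for all of them with probability at least $1-\Lambda^{-2K}$.

Assume this event together with (i) and (ii). Take $k$ as in (iii), and let $X$ be the largest center of a mode in its support. Put $\tau=\Lambda^{-C_2K\ln K}$, with $C_2$ large. Then $\eta<\tau<\ell^{-1/2}$. Let $a$ be the first site $a\ge X$ such that $\abs{A_{\nu,a+1}}\le\tau$ for all modes in the support. By (ii), $a<X+r$, and so $a+n<\ell$. By minimality, or by the definition of $X$ if $a=X$, one of these modes has $\abs{A_{\nu,a}}>\tau$.

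Restricted to $\{1,\dots,a\}$, each of these modes has norm at least $\ell^{-1/2}$ and solves the eigenvalue equation up to an error $\tau$. The shorter box therefore has an eigenvalue $E_\nu$ within $\tau\sqrt\ell\le g/4$ of $\lambda_\nu$. By (i), the $E_\nu$ are $g/2$-separated. Choose the state
\[
Y_\nu=k_\nu v_\nu v_\nu^{\mathsf T},\qquad v_\nu=(A_{\nu,a+1},A_{\nu,a})^{\mathsf T},
\]
for which $\abs Y\ge\tau^2$. If it is evolved with the energies $\lambda_\nu$, then $q_j=\sum_\nu k_\nu A_{\nu,a+1+j}^2$. Replacing $\lambda_\nu$ by $E_\nu$ changes $q_j$ by at most $O(1)^n\tau\sqrt\ell\,\abs Y$. For large $C_2$ this is less than half the right side of eq.~(\ref{eq:lem}). Hence, writing $f_k=\sum_\nu k_\nu\lambda_\nu$, there is a site $l$ with
\begin{equation}
\abs{\partial f_k/\partial\epsilon_l}\ge\gamma_0:=\Lambda^{-CK\ln K}. \label{eq:grad}
\end{equation}

It remains to convert eq.~(\ref{eq:grad}) into a probability. Fix $k$, with nonzero entries $k_1,\dots,k_m$, and fix all potentials except $\epsilon_l$. Then $f_k$ is analytic in $\epsilon_l$. Consider
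\[
\prod_\pi\Big(\sum_{i=1}^mk_i\lambda_{\pi(i)}-y\Big),
\]
where $\pi$ runs over all maps from $\{1,\dots,m\}$ to $\{1,\dots,\ell\}$. This product is symmetric in the eigenvalues, and is therefore a polynomial in $\epsilon_l$ and $y$. Each factor grows at most linearly, so its degree in $\epsilon_l$ is at most $\ell^m$. It vanishes identically in $\epsilon_l$ for at most finitely many $y$. For all other $y$, the equation $f_k=y$ thus has at most $\ell^m$ solutions. A change of variables gives
\[
\mathbb P\big(\abs{f_k}<\sigma,\ \abs{\partial f_k/\partial\epsilon_l}\ge\gamma_0\big)\le\frac{2\sigma\ell^{2K}}{\gamma_0W}.
\]
Sum over the $\ell$ sites and the at most $(2\ell+1)^{2K}$ vectors $k$. For large $C_1$ the total is below $1/\Lambda$. A box is therefore good with probability at least $1/2$.

We now show that a good box is a barrier. We construct an almost conserved norm by the recursion used in refs.~\cite{DHP23,DGHH25}. After rescaling $\psi$, we may assume that $\abs\beta\le1$ and that $\abs{\psi_l}^2\le\delta_T$ in the box. Let $s\le\ell\delta_T$ be the norm in the box, and let $\phi_\nu=\sum_lA_{\nu,l}\psi_l$, so that $\abs{\phi_\nu}^2\le s$. The isolated box has the Hamiltonian $H_2+H_4$, with
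\[
H_2=\sum_\nu\lambda_\nu\abs{\phi_\nu}^2,\qquad H_4=\frac\beta2\sum_{l=1}^\ell\abs{\psi_l}^4 .
\]

For a polynomial in $\phi,\phi^*$, let $\norm\cdot$ be the sum of the moduli of its coefficients. Then $\norm{H_4}\le\ell^3/2$. Let $H_4'$ keep only the quartets of modes whose centers span less than $2r$ sites. By (ii), $\norm{H_4-H_4'}\le\ell^5\eta$. Write $\{Q,H\}$ for the time derivative of $Q$ under the flow of $H$. It obeys
\[
\norm{\{Q,H\}}\le\deg Q\,\deg H\,\norm Q\,\norm H .
\]
Starting from the norm of the modes in the right half, define $Q_2,\dots,Q_K$ by
\begin{equation}
Q_1=\!\sum_{X_\nu>\ell/2}\!\abs{\phi_\nu}^2,\qquad \{Q_{j+1},H_2\}=-\{Q_j,H_4'\}. \label{eq:rec}
\end{equation}

This recursion can be solved. Suppose that $Q_j$ is real-valued, has real coefficients, and is homogeneous of degree $2j$. Then $\{Q_j,H_4'\}$ is real-valued and has purely imaginary coefficients. It therefore contains no monomial that depends only on the $\abs{\phi_\nu}^2$. On every other monomial, $\{\cdot,H_2\}$ acts as multiplication by $-if_k$, where $k\neq0$ and $\sum\abs{k_\nu}\le2j+2$. Dividing by this factor gives a $Q_{j+1}$ of the same kind.

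Only quartets with centers on both sides of $\ell/2$ contribute to $Q_2$. By induction, for $2\le j\le K$ all modes in $Q_j$ satisfy $\abs{X_\nu-\ell/2}<2r(j-1)$. They lie at least $2r$ sites from both ends, so (iii) applies to every divisor. With $\Gamma=4K\ell^3/\sigma$ we obtain
\[
\norm{Q_j}\le\ell\,\Gamma^{j-1},\qquad \norm{\{Q_K,H_4'\}}\le\ell\,\Gamma^K .
\]
By eq.~(\ref{eq:K}), a large enough $C_0$ in eq.~(\ref{eq:thr}) ensures that $\Gamma s\le T^{-10/K}/16\ell$. The sum $Q=Q_1+\dots+Q_K$ then satisfies
\begin{equation}
\abs{Q-Q_1}\le s/8,\qquad \abs{\{Q,H_2+H_4'\}}\le T^{-10}s. \label{eq:Q}
\end{equation}
The omitted part $H_4-H_4'$ adds at most $C\ell^6\eta s$ to $\dot Q$.

The rest of the chain adds the term $i(A_{\nu,1}\psi_0+A_{\nu,\ell}\psi_{\ell+1})$ to $\dot\phi_\nu$. By (ii), its effect on $Q-Q_1$ is at most $C\ell\eta S$. For $Q_1$, use $\abs{A_{\nu,1}}\le\eta$ for the right modes, $\abs{A_{\nu,\ell}}\le\eta$ for the left modes, and completeness. The effect on $\dot Q_1$ is then $2\,\mathrm{Re}(i\psi_\ell^*\psi_{\ell+1})$, up to $C\ell\eta S$. This is exactly minus the current into the sites $l>\ell$. Consequently
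\begin{equation}
\mathcal M=Q+\sum_{l>\ell}\abs{\psi_l}^2\quad\text{obeys}\quad\abs{\dot{\mathcal M}}\le2T^{-10}S. \label{eq:M}
\end{equation}

Finally, tile $\mathbb Z$ with boxes of length $\ell$. They are good independently of each other. With probability at least $1-5T^22^{-6\ln T}\ge1-1/T$, every run of $\lceil6\ln T\rceil$ boxes in $[-2T^2,2T^2]$ contains a good one. This event depends neither on $\beta$ nor on the solution. On it, each layer of $J^+\setminus J$ contains at least $i_*=\lceil5\ln T\rceil$ good boxes.

Let $J_0=J$, and let $J_i$ extend outward so as to include the $i$-th good box on each side. Let $\mathcal M_{\rm L}$ and $\mathcal M_{\rm R}$ belong to the $(i+1)$-th boxes on the left and right. On an unbounded side, put $\mathcal M_{\rm L}=S$ or $\mathcal M_{\rm R}=0$. Since $0\le Q_1\le s$, eq.~(\ref{eq:Q}) gives
\[
S_{J_i}-\tfrac18S_{J_{i+1}}\le\mathcal M_{\rm L}-\mathcal M_{\rm R}\le\tfrac98S_{J^+}.
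\]
Use the left inequality at time $t$ and the right one at time $t'$. By eq.~(\ref{eq:M}),
\[
S_{J_i}(t)\le\tfrac18S_{J_{i+1}}(t)+\tfrac98S_{J^+}(t')+4T^{-9}S .
\]
Iterating $i_*$ times yields
\[
S_J(t)\le\tfrac97S_{J^+}(t')+(8^{-i_*}+5T^{-9})S .
\]
This implies eq.~(\ref{eq:main}) and completes the proof.

The result has limits. At constant $\beta$ we have not proved an all-time bound on $m_2$ without an assumption such as eq.~(\ref{eq:hyp}). What remains is to exclude a lump of density $t^{-o(1)}$ that wanders to distances growing as a power of $t$. By eq.~(\ref{eq:m2}), this is the only way for a power law to survive. Our constants are large and have not been optimized, so nothing here conflicts with the simulations of ref.~\cite{L10}. We do not derive the exponents $1/2$ and $1/3$ of the intermediate stages, and we do not treat the Klein-Gordon chain. Our estimates cover all initial data, and typical thermal states may be slower still \cite{B11}.

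To conclude, Anderson eigenvalues avoid resonances almost as well as independent frequencies, at every disorder strength. A dilute layer of the DNLS chain is therefore opaque for times $\exp(\abs{\ln\delta}^{2-o(1)})$. For packets whose density falls off with distance, the crossover from strong to weak chaos must be followed by a further slowdown, within a time polynomial in the localization length. Beyond it, the second moment grows at most as $\exp[(\ln t)^{1/2+o(1)}]$.

\begin{thebibliography}{99}
\bibitem{A58} P. W. Anderson, Phys. Rev. \textbf{109} (1958) 1492.
\bibitem{KS80} H. Kunz and B. Souillard, Commun. Math. Phys. \textbf{78} (1980) 201.
\bibitem{PS08} A. S. Pikovsky and D. L. Shepelyansky, Phys. Rev. Lett. \textbf{100} (2008) 094101.
\bibitem{FKS09} S. Flach, D. O. Krimer and Ch. Skokos, Phys. Rev. Lett. \textbf{102} (2009) 024101.
\bibitem{L10} T. V. Laptyeva, J. D. Bodyfelt, D. O. Krimer, Ch. Skokos and S. Flach, EPL \textbf{91} (2010) 30001.
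\bibitem{F10} S. Flach, Chem. Phys. \textbf{375} (2010) 548.
\bibitem{B14} D. M. Basko, Phys. Rev. E \textbf{89} (2014) 022921.
\bibitem{B11} D. M. Basko, Ann. Phys. (N.Y.) \textbf{326} (2011) 1577.
\bibitem{WZ09} W.-M. Wang and Z. Zhang, J. Stat. Phys. \textbf{134} (2009) 953.
\bibitem{BFG88} G. Benettin, J. Fr\"ohlich and A. Giorgilli, Commun. Math. Phys. \textbf{119} (1988) 95.
\bibitem{CSZ21} H. Cong, Y. Shi and Z. Zhang, arXiv:2006.04332.
\bibitem{MSWZ26} L. Mi, Y. Sun, P. Wang and J. Zhao, arXiv:2612.26818.
\bibitem{DGHH25} W. De Roeck, L. Giacomin, A. Hannani and F. Huveneers, arXiv:2502.02344.
\bibitem{BW07} J. Bourgain and W.-M. Wang, Ann. Math. Stud. \textbf{163} (2007) 21.
\bibitem{CS20} H. Cong and Y. Shi, arXiv:2008.10171.
\bibitem{DHP23} W. De Roeck, F. Huveneers and O. A. Pro\'sniak, arXiv:2308.11243.
\bibitem{FKS08} S. Fishman, Y. Krivolapov and A. Soffer, arXiv:0809.0121.
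\bibitem{K11} F. Klopp, Commun. Math. Phys. \textbf{303} (2011) 233.
\bibitem{LW22} W. Liu and W.-M. Wang, arXiv:2201.00173.
\bibitem{M96} N. Minami, Commun. Math. Phys. \textbf{177} (1996) 709.
\bibitem{SVW98} C. Shubin, R. Vakilian and T. Wolff, Geom. Funct. Anal. \textbf{8} (1998) 932.
\end{thebibliography}
\end{document}
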